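\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\X}{\mathcal X_L}
\newcommand{\tX}{\widetilde{\mathcal X}}
\newcommand{\tD}{\widetilde{\mathcal D}}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Sp}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathbf m}
\newcommand{\hL}{\widehat L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}
\newcommand{\D}{\Diff_0(M)}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
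\newtheorem*{remarks}{Remarks}

\begin{document}
\title{The space of Anosov diffeomorphisms in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an Anosov automorphism of an infranilmanifold $M$, and let $\X$ be the space of Anosov diffeomorphisms in its homotopy class. For $M=\T^3$ we prove that $\X$ is homotopy equivalent to $\T^3$; in particular it is connected. More generally, if the stable and unstable bundles both have dimension at most three, then $\X$ is homotopy equivalent to a finite quotient of the group of diffeomorphisms homotopic to the identity. If one of the bundles has dimension at least six, we show that the isotopy class of $L$ alone contains infinitely many components of $\X$.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed manifold $M$ is \emph{Anosov} if $TM$ is the sum of two $Df$-invariant subbundles $E^s$ and $E^u$ such that some iterate of $Df$ strictly contracts $E^s$ and strictly expands $E^u$. The basic examples are hyperbolic automorphisms of infranilmanifolds. By the theorem of Franks and Manning \cite{F,M}, any other Anosov diffeomorphism of an infranilmanifold is topologically conjugate to one of these. The conjugacy is rarely smooth, and it does not tell us whether the two maps can be joined by a path of Anosov diffeomorphisms.

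Fix an Anosov automorphism $L$ of an $n$-dimensional infranilmanifold $M$, and fix $r\in\{1,2,\dots,\infty\}$. Write $\X$ for the space of $C^r$ Anosov diffeomorphisms homotopic to $L$, and $\D$ for the group of $C^r$ diffeomorphisms homotopic to the identity. Both carry the $C^r$ topology. The centralizer $Z$ of $L$ in $\D$ is a finite group of translations, and conjugation defines a map
\[
\iota\colon \D/Z\longrightarrow \X,\qquad gZ\mapsto gLg^{-1}.
\]

Farrell and Gogolev \cite{FG} proved that $\X\simeq\T^2$ when $M=\T^2$. They also proved that the image of $\iota$ meets infinitely many components of $\X$ when $n\ge10$. On $\T^2$ they deform the stable and unstable Jacobians by means of equilibrium states, as in Cawley's work \cite{C}. Gu and Shi \cite{GS} recently obtained the analogous result for transitive Anosov flows on $3$-manifolds. In both theorems the bundles are one-dimensional, so hyperbolicity is a condition on two scalar cocycles. This is no longer so on $\T^3$, where, as far as we know, even the connectedness of $\X$ has been open.

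We proceed differently. We take an isotopy along the unstable leaves whose intermediate stages need not be hyperbolic. We perform it at different times in different places, so that each orbit meets an intermediate stage only rarely. (The observation that a bounded defect is harmless if orbits seldom meet it goes back to Farrell and Jones \cite{FJ}; see also \cite{FG2}.) This succeeds away from finitely many periodic orbits. What remains is a question about non-separating spheres in the orbit space of a source, which is a sphere bundle over the circle. In low dimensions these spheres are unknotted, even in families. In high dimensions they can be knotted, and this gives a new invariant of the components of $\X$.

\section{Results}

We write $M=\Gamma\backslash N$. Here $N$ is a simply connected nilpotent Lie group and $\Gamma$ is a torsion-free cocompact lattice in $N\rtimes G$, for a finite group $G$ of automorphisms of $N$. An \emph{Anosov automorphism} is a diffeomorphism of $M$ covered by an affine map of $N$ whose linear part has no eigenvalue of modulus one. Let $d^s$ and $d^u$ be the dimensions of the stable and unstable bundles of $L$.

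\begin{theorem}\label{t:three}
For every Anosov automorphism $L$ of $\T^3$, the space $\X$ is homotopy equivalent to $\T^3$. In particular, any two homotopic Anosov diffeomorphisms of $\T^3$ are joined by a path of Anosov diffeomorphisms.
\end{theorem}

This is a special case of our main result.

\begin{theorem}\label{t:main}
Let $L$ be an Anosov automorphism of an infranilmanifold $M$ with $d^s\le3$ and $d^u\le3$. Then $\iota\colon\D/Z\to\X$ is a homotopy equivalence.
\end{theorem}

The hypothesis always holds if $n\le4$. Some bound on the dimensions is necessary.

\begin{theorem}\label{t:high}
Suppose that $d^s\ge6$ or $d^u\ge6$. Then there are Anosov diffeomorphisms $f_1,f_2,\dots$, all isotopic to $L$, such that $f_i$ and $gf_jg^{-1}$ lie in different components of $\X$ whenever $i\ne j$ and $g\in\D$.
\end{theorem}

The components found in \cite{FG} all contain conjugates of $L$. At most one of those in Theorem~\ref{t:high} does. We prove Theorem~\ref{t:high} in Appendix~\ref{a:high}.

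Next we set up the three propositions from which Theorem~\ref{t:main} follows. By smooth approximation, the weak homotopy types of $\X$ and $\D$ do not depend on $r$, so from now on $r=\infty$. A reader interested only in tori may take $N=\R^n$ and $\Gamma=\mathbb Z^n$ throughout.

Placing the origin at a fixed point, we may assume that $L$ is covered by an automorphism of $N$, also denoted by $L$. We identify all tangent spaces of $N$ with the Lie algebra $\n$ by left translations. The hyperbolic splitting $\n=\n^s\oplus\n^u$ is $G$-invariant, and its summands are the Lie algebras of subgroups $N^s$ and $N^u$. The stable and unstable leaves of $L$ are the cosets $xN^s$ and $xN^u$. Any two cosets $xN^s$ and $yN^u$ meet in a single point $[x,y]$, which depends smoothly on $x$ and $y$. We fix a $G$-invariant inner product on $\n$ for which $\n^s\perp\n^u$, and for which $L$ contracts $\n^s$ and expands $\n^u$. For a linear isomorphism $A$ we put $\m(A)=\|A^{-1}\|^{-1}$.

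A map of $M$ homotopic to the identity will be represented by a lift to $N$ that commutes with $\Gamma$. A map homotopic to $L$ will be represented by a lift $F$ with $F\gamma=(L\gamma L^{-1})F$ for all $\gamma\in\Gamma$. Let $\tD$ and $\tX$ be the spaces of such lifts of elements of $\D$ and $\X$. By \cite{F,M}, for each $f\in\tX$ there is a unique homeomorphism $h_f$ commuting with $\Gamma$ such that $h_ff=Lh_f$, and it depends continuously on $f$.

A \emph{$u$-map for $f$} is a homeomorphism $\eta$ of $N$ that commutes with $\Gamma$ and satisfies $\eta(x)\in h_f(x)N^u$ for all $x$. It takes the unstable leaves of $f$ onto those of $L$. It is \emph{regular} on an open set if there it is a $C^\infty$ local diffeomorphism along the leaves and all its leafwise derivatives are continuous. For a family of maps we also require continuity of these derivatives in the parameter. The first leafwise derivative is denoted by $D^u\eta$.

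Let $\G^u$ be the space of maps $L\eta$, where $\eta$ is a regular $u$-map for $L$, with the leafwise $C^\infty$ topology. Let $\E^u\subset\G^u$ be the open set of those $\phi$ for which $\m(D^u\phi^j)>1$ everywhere, for some $j\ge1$. Reversing time, we define $s$-maps and the spaces $\E^s\subset\G^s$.

Below $B$ is a cube of any dimension, possibly a point. A \emph{null-homotopy} of a family that equals $L$ on $\partial B$ is a homotopy rel $\partial B$ to the constant family $L$.

\begin{prop}\label{p:smooth}
Assume $d^u\le3$. Let $f_b\in\tX$, $b\in B$, be a continuous family, and let $\eta_b$ be a continuous family of $u$-maps for $f_b$ that is regular for $b$ near $\partial B$. Then $\eta_b$ is homotopic to a regular family, through $u$-maps for $f_b$ and relative to a neighborhood of $\partial B$.
\end{prop}

\begin{prop}\label{p:tower}
Assume $d^u\le3$. If a map $(B,\partial B)\to(\E^u,L)$ is null-homotopic in $\G^u$, then it is null-homotopic in $\E^u$.
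\end{prop}

Both propositions have stable versions, obtained by passing to inverses. The third proposition holds in all dimensions.

\begin{prop}\label{p:glue}
Let $f_b\in\tX$, $b\in B$, be a continuous family such that, near $\partial B$, the maps $h_b=h_{f_b}$ form a continuous family in $\tD$. Let $\eta^u_b$ and $\eta^s_b$ be regular families of $u$-maps and $s$-maps for $f_b$, equal to $h_b$ near $\partial B$. Suppose that
\[
\phi_b=\eta_b^uf_b(\eta_b^u)^{-1}\quad\text{and}\quad\psi_b=\eta_b^sf_b(\eta_b^s)^{-1}
\]
are null-homotopic in $\E^u$ and $\E^s$, respectively. Then there is a continuous family $\Theta_b\in\tD$, equal to $h_b$ on $\partial B$, such that $\Theta_bf_b\Theta_b^{-1}$ is null-homotopic in $\tX$.
\end{prop}

These propositions are proved in Appendices~\ref{a:smooth}, \ref{a:tower} and~\ref{a:glue}. The restriction on dimensions comes mainly from the following theorem of Smale \cite{S} and Hatcher \cite{H83}.

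\begin{fact}\label{f:smale}
Let $d\le3$. The group $\Diff_c(\R^d)$ of compactly supported diffeomorphisms and the space $\Top(d)/O(d)$ are weakly contractible, and $O(d)\to\Diff(\DD^d)$ is a weak homotopy equivalence.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Both spaces are metrizable manifolds, so it suffices to show that $\iota$ is a weak equivalence \cite{P}.

The center $\Gamma_0$ of $\Gamma$ is a lattice in a vector group of central translations of $N$ that commute with $\Gamma$, and $L$ acts hyperbolically on this vector group. The lifts of $L$ in $\tX$ are the maps $zL$, $z\in\Gamma_0$. Each equals $cLc^{-1}$ for exactly one $c\in(I-L)^{-1}\Gamma_0$. By uniqueness of the conjugacy, $Z=(I-L)^{-1}\Gamma_0/\Gamma_0$. Hence the map
\[
\tilde\iota\colon\tD\to\tX,\qquad g\mapsto gLg^{-1},
\]
is bijective on the fibers of the coverings $\tD\to\D/Z$ and $\tX\to\X$. So it is enough to prove that $\tilde\iota$ is a weak equivalence.

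Let $g\colon\partial B\to\tD$ be continuous and let $f\colon B\to\tX$ extend $\tilde\iota g$. We must extend $g$ to $B$ so that $\tilde\iota g$ is homotopic to $f$ rel $\partial B$. After inserting a collar, we may assume that $g$ is defined and $h_b=g_b^{-1}$ near $\partial B$.

Proposition~\ref{p:smooth} gives a homotopy $\eta^u_{b,t}$ from $h_b$ to a regular family $\eta_b^u$. We take it stationary for $t$ near $0$ and $1$. Put
\[
\phi_{b,t}=\eta^u_{b,t}\,f_b\,(\eta^u_{b,t})^{-1}.
\]
This map equals $L$ if $t=0$ or $b\in\partial B$, and $\phi_b=\phi_{b,1}$ belongs to $\E^u$. The maps $L^{-1}\phi_{b,t}$ are $u$-maps for $L$, regular near the boundary of $B\times[0,1]$. A second application of Proposition~\ref{p:smooth} shows that $\phi_b$ is null-homotopic in $\G^u$. By Proposition~\ref{p:tower} it is null-homotopic in $\E^u$.

The same argument gives $\eta^s_b$ and a null-homotopy of $\psi_b$ in $\E^s$. Now Proposition~\ref{p:glue} provides a family $\Theta_b$ and a null-homotopy of $\Theta_bf_b\Theta_b^{-1}$. Conjugating back, we obtain a homotopy rel $\partial B$ from $f_b$ to $\Theta_b^{-1}L\Theta_b$. Thus $\Theta_b^{-1}$ is the required extension of $g$.
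\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:three}]
Every element of $\Diff_0(\T^n)$ is uniquely a translation followed by a diffeomorphism fixing $0$. Since $\T^n/Z\cong\T^n$, the space $\Diff_0(\T^n)/Z$ is homeomorphic to $\Diff_0(\T^n)$. Finally, $\Diff_0(\T^3)\simeq\T^3$ by \cite{H76,H83}.
\end{proof}

\begin{remarks}\leavevmode
\begin{enumerate}
\item In the same way, $\X\simeq\Diff_0(\T^4)$ for every Anosov automorphism of $\T^4$.
\item Farrell and Gogolev ask in \cite{FG} for which $g\in\D$ the map $gL$ is isotopic to an Anosov diffeomorphism. If $d^s,d^u\le3$, then by Theorem~\ref{t:main} this happens exactly when $g$ is isotopic to $aLa^{-1}L^{-1}$ for some $a\in\D$.
\item We do not decide whether $\iota$ is a homotopy equivalence when $\max(d^s,d^u)$ is $4$ or $5$. The results of Budney and Gabai \cite{BG1,BG2} suggest that it is not.
\end{enumerate}
\end{remarks}

\appendix

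\section{Proof of Proposition~\ref{p:smooth}}\label{a:smooth}

Put $d=d^u$. The proof is a handle induction in which the directions transverse to the leaves are treated as parameters. We use smoothing theory \cite{BL}, \cite[Essay~V]{KS} in the form that it takes when $\Top(d)/O(d)$ is contractible.

\begin{fact}\label{f:emb}
Let $W$ be a smooth manifold of dimension $d\le3$. Consider embeddings of the handle $\DD^i\times\DD^{d-i}$ in $W$ that meet $\partial W$ exactly in the attaching region $\partial\DD^i\times\DD^{d-i}$ and agree near this region with a given smooth embedding. The inclusion of the smooth such embeddings in the locally flat ones is a weak homotopy equivalence.
\end{fact}

\begin{lemma}\label{l:handle}
Let $Y$ be a cube, $Y_0$ a union of its faces, and $U=\DD^i\times\R^{d-i}$. Let $e_y\colon U\to\R^d$, $y\in Y$, be a continuous family of topological embeddings that is regular near $(Y_0\times U)\cup(Y\times\partial U)$. Then there is a continuous family of isotopies $\xi_{y,t}$ of $U$, starting at the identity and supported in a compact subset of $(Y\setminus Y_0)\times\inter U$, such that $e_y\xi_{y,1}$ is regular near $Y\times\DD^i\times\{0\}$.
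\end{lemma}

\begin{proof}
Let $U_j$ be the product of $\DD^i$ and the open ball of radius $j$, and put $J=2\dim Y+3$. By smooth isotopy extension, we may compose $e_y$ with diffeomorphisms of $\R^d$ so that it is independent of $y$ near $\partial U\cap\overline U_J$. Triangulate $Y$ so finely that $e_y(\overline U_j)\subset e_{y'}(U_{j+1})$ whenever $1\le j<J$ and $y,y'$ lie in a common simplex.

For each $l$-simplex $\tau$ choose $y_\tau\in\tau$ and put $W_\tau=e_{y_\tau}(U_{2l+2})$. This is a smooth manifold with boundary. It contains $W_{\tau'}$ for every face $\tau'$ of $\tau$, and $e_y(\overline U_1)\subset W_\tau\subset e_y(U)$ for $y\in\tau$. By Fact~\ref{f:emb} and induction over the skeleta, there is a deformation $e_{y,t}$ of $e_y|\overline U_1$ to a family of smooth embeddings that takes place in $W_\tau$ when $y\in\tau$. It is stationary near the attaching region and near $Y_0$.

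Now $e_y^{-1}e_{y,t}$ is a family of isotopies of $\overline U_1$ in $U$. The topological isotopy extension theorem \cite{EK} extends its restriction to $\overline U_{1/2}$ to the required $\xi_{y,t}$.
\end{proof}

The unstable leaves of the maps $f_b$ laminate $B\times M$, with charts $\R^a\times\R^d$ whose transition maps are regular. In such a chart, $\eta$ is a family of open embeddings of $\R^d$ in $N^u\cong\R^d$. By compactness it suffices to prove the following. If $\eta$ is regular near a closed set $C$, and $K$ is a compact subset of a chart, then $\eta$ can be made regular near $C\cup K$ by precomposing with a leafwise isotopy supported in the chart and away from $C$.

Cover $K$ by finitely many cubes of a grid so fine that $\eta$ is regular near each of these cubes that meets $C$. Call the faces of the latter cubes \emph{finished}. We treat the other faces in order of increasing dimension. The next face is the product of a cube in $\R^a$ and an $i$-cube in $\R^d$, and $\eta$ is already regular near its boundary. Shrink both factors slightly and thicken them in the normal directions, to obtain a set
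\[
(Y'\times Y'')\times(\DD^i\times\R^{d-i}).
\]
If the thickening is thin enough, this set misses $C$ and the finished faces, and $\eta$ is regular near the part lying over $\partial(Y'\times\DD^i)$. Apply Lemma~\ref{l:handle} with $Y=Y'\times Y''$ and $Y_0=\partial Y'\times Y''$. Damp out the isotopy near $\partial Y''$ by multiplying $t$ by a cutoff function on $Y''$. This finishes the face and completes the induction.\qed

\section{Proof of Proposition~\ref{p:tower}}\label{a:tower}

Only Step~4 below uses the assumption $d^u\le3$. We fix $\mu>1$ with $\m(L|\n^u)\ge\mu$, and we are free to decrease it.

\subsection{Step 1: functions that rarely switch along orbits}

Call a finite word with letters in $[0,1]$ \emph{simple} if it can be cut into at most $c=4n+7$ pieces, each of which is a single letter, a string of zeros, or a string of ones. The next lemma is in the spirit of the marker lemmas of topological dynamics; compare \cite{Li}.

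\begin{lemma}\label{l:switch}
Let $\ell\ge1$, let $P\subset M$ be the set of periodic points of $L$ of period less than $2\ell$, and let $U$ be an open neighborhood of $P$. There is a smooth homotopy $\sigma_t\colon M\to[0,1]$, $t\in[0,2]$, such that $\sigma_0\equiv0$, $\sigma_2\equiv1$ outside $U$, and the word
\[
\sigma_t(x),\ \sigma_t(Lx),\ \dots,\ \sigma_t(L^{\ell-1}x)
\]
is simple for all $x$ and $t$.
\end{lemma}

\begin{proof}
Choose a smooth positive function $\theta$ with $\theta>3$ on $P$ and $\theta<1$ outside $U$. For $x\notin P$ the points $L^ix$, $|i|<\ell$, are distinct. By transversality we may therefore perturb $\theta$ so that, for every $x\notin P$, no $n+2$ of the numbers $\theta(L^ix)$, $|i|<\ell$, are equal. By compactness there is $\delta\in(0,1)$ such that, for all $x\in M$ and $t\in[0,2]$, at most $n+1$ of these numbers lie in $[t-\delta,t]$.

Let $\beta\colon\R\to[0,1]$ be a smooth monotone function that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put
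\[
\sigma_t(x)=1-\prod_{j=0}^{\ell-1}\Bigl(1-\beta\Bigl(\frac{\ell}{\delta}\bigl(t-\theta(L^{-j}x)\bigr)-j\Bigr)\Bigr).
\]
Then $\sigma_0\equiv0$, and the factor $j=0$ shows that $\sigma_2=1$ outside $U$.

For $0\le a<\ell$ we have $\sigma_t(L^ax)=1-\prod_{|i|<\ell}(1-p_i(a))$, where
\[
p_i(a)=\beta\Bigl(\frac{\ell}{\delta}\bigl(t-\theta(L^ix)\bigr)-(a-i)\Bigr)\quad\text{if } i\le a<i+\ell,
\]
and $p_i(a)=0$ otherwise. There are three cases.

If $\theta(L^ix)>t$, then $p_i\equiv0$. If $\theta(L^ix)<t-\delta$, then $p_i$ is the indicator function of $[i,i+\ell)$. This interval meets $[0,\ell)$ in an initial or a final segment, so two cuts account for all such $i$ together. Each of the remaining $p_i$, of which there are at most $n+1$, is non-increasing on $[i,i+\ell)$ and takes at most one value other than $0$ and $1$. Four cuts account for each of them. In total we have made at most $4n+6$ cuts.
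\end{proof}

\subsection{Step 2: models near periodic orbits}

Let $P\subset M$ be a finite $L$-invariant set, and choose a lift $\tilde p\in N$ of each $p\in P$. Define
\[
\pi\colon\widehat M=P\times\n^s\times N^u\to M,\qquad \pi(p,z,y)=\Gamma\,\tilde p\exp(z)\,y .
\]
This local diffeomorphism is isometric on the leaves $\{(p,z)\}\times N^u$. It satisfies $\pi\hL=L\pi$, where $\hL(p,z,y)=(Lp,A_pz,A_py)$ and $A_p$ is $L$ followed by an element of $G$. The leaves with $z=0$ are called \emph{central}. The map $\pi$ is injective on their union, hence near every compact subset of their union.

A \emph{box} is a set $S=\bigsqcup_p\{p\}\times\Omega_p^s\times\Omega_p^u$, where $\Omega^s_p$ and $\log\Omega^u_p$ are closed ellipsoids centered at the origin such that
\[
A_p\Omega_p^s\subset\Omega^s_{Lp}\quad\text{and}\quad A_p\Omega_p^u\supset\Omega^u_{Lp}.
\]
Round balls of fixed radii give examples. The box is \emph{$T$-embedded} if $\pi$ is injective on $\bigcup_{j=0}^T\hL^jS$. The image under $\hL$ of a $T$-embedded box is again one. For $0<\tau\le1$, let $S^\tau\subset S$ be obtained by replacing $\Omega_p^s$ with $\tau\Omega_p^s$. For any $S$ and $T$, the box $S^\tau$ is $T$-embedded when $\tau$ is small.

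A \emph{model} supported in $S$ is a map
\[
\Psi(p,z,y)=(Lp,A_pz,\Psi_{p,z}(y))
\]
that equals $\hL$ outside $S$, where the $\Psi_{p,z}$ are diffeomorphisms of $N^u$ depending continuously on $z$. If $\pi$ is injective on $S$, the \emph{implant} $\overline\Psi\in\G^u$ is defined by $\overline\Psi\pi=\pi\Psi$ on $S$ and $\overline\Psi=L$ outside $\pi S$. Replacing $\Psi_{p,z}$ by $\Psi_{p,z/\tau}$ gives a model $\Psi^\tau$ supported in $S^\tau$. It is conjugate to $\Psi$ by a leafwise isometry.

For $C\ge1$ and $\nu>1$, we say that $\Psi$ is \emph{$(C,\nu)$-expanding on $S$} if
\[
\m(D^u\Psi^j(x))\ge C^{-1}\nu^j\quad\text{whenever } x,\Psi x,\dots,\Psi^{j-1}x\in S .
\]
A diffeomorphism of $\R^d$ is a \emph{sink} if it has a hyperbolic attracting fixed point that attracts all points. It is a \emph{source} if its inverse is a sink. We call $\Psi$ \emph{good} if its first return map to each central leaf is a source.

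\begin{lemma}\label{l:model}
Consider models supported in a box $S$.
\begin{enumerate}
\item If $\Psi$ is $(C,\nu)$-expanding on $S$, then it is good. If moreover $S$ is $T$-embedded and $\mu^{T/2}>C$, then $\overline{\Psi^\tau}\in\E^u$ for all $\tau\in(0,1]$.
\item A compact family of good models is $(C,\nu)$-expanding on $S$ for some $C$ and $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A point $(p,z,y)$ with $z\in\Omega^s_p$ and $y\notin\Omega_p^u$ never enters $S$ in forward time. Thus a central orbit spends an initial interval of time in $S$ and then follows $\hL$. So a power of the inverse of the return map is a contraction of the complete metric space $N^u$, and $\Psi$ is good.

For the second claim we may take $\tau=1$, since the hypotheses pass to $\Psi^\tau$ and $S^\tau$. We have $\Psi S=\hL S$. Hence an orbit that leaves $S$ spends the next $T$ steps in $\bigcup_{j\le T}\hL^jS\setminus S$, and this set projects outside $\pi S$. So every visit of a $\overline\Psi$-orbit to $\pi S$ is the projection of a $\Psi$-orbit segment in $S$. Between two visits there are at least $T$ steps of $L$. Half of the expansion gained during these steps pays for the constant $C$, and we get
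\[
\m(D^u\overline\Psi{}^j)\ge C^{-1}\min(\nu,\sqrt\mu)^j .
\]

(2) A full orbit contained in $S$ has $z=0$, because its past is bounded. Since its future is also bounded, it is one of the repelling periodic orbits. Some iterate of $\Psi$ has $\m\ge2$ along the leaves on a neighborhood $O$ of these periodic orbits. By compactness, every orbit segment in $S$ lies in $O$, except for a bounded number of initial and final steps. The bound and the iterate can be chosen uniformly over the family, and the estimate follows.
\end{proof}

\subsection{Step 3: deformation to an implant}

Let $\phi_b\in\E^u$ be the given family. Let $\phi_{b,a}\in\G^u$, $a\in[0,1]$, be a null-homotopy, with $\phi_{b,0}=\phi_b$ and $\phi_{b,1}=L$. Elements of $\G^u$ have the form $x\mapsto L(x)\exp v(x)$, where $v$ takes values in $\n^u$. Such a map lies in $\G^u$ as soon as its leafwise derivative is invertible, because it is proper on leaves. So, by averaging $v$ in $a$, we may assume that $\phi_{b,a}$ is smooth in $a$.

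After decreasing $\mu$, choose $K\ge1$ such that
\[
\m(D^u\phi_{b,a})\ge\mu/K\quad(a\in[0,1]),\qquad \m(D^u\phi_{b,a}^j)\ge\mu^j/K\quad(a\in\{0,1\},\ j\ge1).
\]
We now make our choices in the following order.
\begin{enumerate}
\item Choose $\ell$ with $K^{-c}\mu^\ell\ge3$. This determines the set $P$ of Lemma~\ref{l:switch}.
\item Put $C=2K^\ell$ and $\nu=2^{1/\ell}$, and choose $T$ with $\mu^{T/2}>C$.
\item Choose a $T$-embedded box $S_0$, and take $\sigma_t$ from Lemma~\ref{l:switch} with $U=\pi(\inter S_0)$.
\item For a large integer $k$, define
\[
\Phi_{b,t}(x)=\phi_{b,\,\sigma_t(L^{-k}x)}(x),\qquad t\in[0,2].
\]
\end{enumerate}

The derivative of $\sigma_t\circ L^{-k}$ along the unstable leaves is $O(\mu^{-k})$. Hence, for large $k$, we have $\Phi_{b,t}\in\G^u$ and $\m(D^u\Phi_{b,t})\ge1/K$.

For $j\le\ell$, the point $\Phi_{b,t}^j(x)$ lies on the leaf of $L^jx$, at a leafwise distance from $L^jx$ that is bounded independently of $k$. So the value of $\sigma_t\circ L^{-k}$ at this point differs by $O(\mu^{-k})$ from $w_j=\sigma_t(L^{j}L^{-k}x)$. Consequently
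\[
D^u\Phi_{b,t}^\ell(x)-D^u\bigl(\phi_{b,w_{\ell-1}}\circ\dots\circ\phi_{b,w_0}\bigr)(x)\longrightarrow0\qquad(k\to\infty),
\]
uniformly in $b$, $t$ and $x$. The word $w_0,\dots,w_{\ell-1}$ is simple, so the second term has $\m\ge K^{-c}\mu^\ell\ge3$. Fix $k$ so large that $\m(D^u\Phi_{b,t}^\ell)\ge2$. Then
\begin{equation}\label{e:exp}
\m(D^u\Phi_{b,t}^j)\ge C^{-1}\nu^j\qquad(j\ge0).
\end{equation}

Thus $\Phi_{b,t}$ is a homotopy in $\E^u$, rel $\partial B$, that starts at $\phi_b$. Its end $\Phi_{b,2}$ equals $L$ outside $L^kU$. So it is the implant of a model $\Psi_b$ supported in the $T$-embedded box $S=\hL^kS_0$. By \eqref{e:exp}, $\Psi_b$ is $(C,\nu)$-expanding on $S$. By Lemma~\ref{l:model}(1), the models $\Psi_b$ are good, and $\phi_b$ is homotopic in $\E^u$, rel $\partial B$, to $\overline{\Psi_b^\tau}$ for every $\tau\in(0,1]$.

\subsection{Step 4: removal of the implant}

For a linear automorphism $A$ of $\R^d$ with $\|A\|<1$, let $\Q(A)$ be the space of sinks that equal $A$ outside a compact set. Compact families are understood to have a common compact set. The following lemma is proved in Appendix~\ref{a:sink}.

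\begin{lemma}\label{l:sink}
If $d\le3$, then $\Q(A)$ is weakly contractible.
\end{lemma}

Identify $N^u$ with $\R^d$ by the exponential map. Along an orbit of period $q$ in $P$, the $q$ central maps $\Psi_{p,0}$ of a model are determined by $q-1$ of them together with the return map, and these can be chosen independently. So the central maps of good models along this orbit form a space homeomorphic to $\Diff_c(\R^d)^{q-1}\times\Q(A)$, where $A$ is the inverse of the linear return map. By Fact~\ref{f:smale} and Lemma~\ref{l:sink}, the central maps of $\Psi_b$ can be deformed rel $\partial B$ to those of $\hL$, with all return maps remaining sources.

Since $\Diff_c(\R^d)$ is weakly contractible, this deformation extends from $z=0$ to all $z$, as a deformation that is stationary for large $z$ and for $b\in\partial B$ and that ends at $\hL$. We obtain a homotopy $\Psi_{b,t}$ of good models from $\Psi_b$ to $\hL$, supported in some box $S'\supset S$.

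By Lemma~\ref{l:model}(2), these models are $(C',\nu')$-expanding on $S'$. Choose $T'$ with $\mu^{T'/2}>C'$, and then $\tau$ so small that $(S')^\tau$ is $T'$-embedded. By Lemma~\ref{l:model}(1), the implants of $\Psi_{b,t}^\tau$ form a null-homotopy of $\overline{\Psi_b^\tau}$ in $\E^u$. Together with Step~3, this proves Proposition~\ref{p:tower}.\qed

\section{Proof of Lemma~\ref{l:sink}}\label{a:sink}

Write $\DD=\DD^d$. A \emph{ball} is the image of a smooth embedding $\DD\to\R^d$. We give the set of balls the $C^\infty$ topology, and we write $D<E$ if $D\subset\inter E$. For a sink $\psi$, put
\[
\Sp(\psi)=\{D:\psi D<D\}.
\]

\begin{lemma}\label{l:balls}
If $d\le3$, then $\Sp(\psi)$ is weakly contractible.
\end{lemma}

For $d=3$ and orientation-preserving $\psi$, this is essentially Hatcher's theorem on $S^1\times S^2$ \cite{H81}. We need the other orientation as well, so we give a proof. It combines the usual innermost disk surgery with a comparison between a space of submanifolds and a discrete complex, of the kind used in \cite{BBS}.

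\begin{proof}
Let $p$ be the fixed point. It lies in the interior of every $D\in\Sp=\Sp(\psi)$.

Suppose first that $d=1$. If $\psi$ is increasing, $\Sp$ consists of all intervals $[a,a']$ with $a<p<a'$. If $\psi$ is decreasing, it consists of those with $a'>p$ and $\psi^{-1}(a')<a<\psi(a')$. Both sets are contractible.

Now let $d=2$ or $3$. For $D\in\Sp$, the sphere $\partial D$ projects to an embedded sphere $\Sigma_D$ in the closed manifold $W=(\R^d\setminus p)/\psi$. Conversely, by the Schoenflies theorem, a smooth sphere that encloses $p$ and projects injectively to $W$ bounds a ball in $\Sp$.

Let $\K$ be the simplicial complex whose simplices are the finite chains $D_0<\dots<D_j$ in $\Sp$ with $\psi D_j<D_0$. It is a flag complex. Two vertices $D$ and $E$ are adjacent exactly when $\partial E$ lies in one of the two components of the complement of $\bigcup_i\psi^i\partial D$ that abut $\partial D$.

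\smallskip\noindent\emph{The complex $\K$ is contractible.}
Let $V$ be a finite set of vertices. We contract the full subcomplex on $V$ inside $\K$. We may replace $D\in V$ by any $D'$ that is adjacent to $D$ and to all neighbors of $D$ in $V$, because the replacement map is contiguous to the inclusion. Choose $D_*\in\Sp$ such that $\Sigma=\Sigma_{D_*}$ is transverse to $\Sigma_D$ for all $D\in V$. Suppose that $\Sigma$ meets one of these spheres.

If $d=3$, consider all disks in $\Sigma$ bounded by a circle of $\Sigma\cap\Sigma_D$ for some $D\in V$. Choose one that is minimal under inclusion, say $\Delta$, with boundary on $\Sigma_D$. Its interior misses $\Sigma_D$. If $E\in V$ is a neighbor of $D$, then $\Sigma_E$ misses $\partial\Delta$, and so by minimality it misses $\Delta$. Surger $\partial D$ along a lift of $\Delta$, and push the two resulting spheres off $\partial D$ to the side of $\Delta$. By mod $2$ homology, one of them encloses $p$. Call it $\partial D'$.

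If $d=2$, the curves $\Sigma$ and $\Sigma_D$ are two-sided, essential and homotopic, so they form a bigon if they meet \cite{E}. Choose a bigon $\Delta$ that is minimal over all $D\in V$. Its interior misses $\Sigma$ and $\Sigma_D$, and it misses $\Sigma_E$ for all neighbors $E\in V$ of $D$. Obtain $\partial D'$ by pushing a parallel copy of $\partial D$ across a lift of $\Delta$.

In both cases $\Sigma_{D'}$ is embedded, is disjoint from $\Sigma_D$, and meets $\Sigma$ in fewer components than $\Sigma_D$ does. It lies in a small neighborhood of the connected set $\Sigma_D\cup\Delta$. So $D'$ is adjacent to $D$ and to its neighbors in $V$, and we replace $D$ by $D'$. After finitely many steps, all the spheres $\Sigma_D$ miss $\Sigma$.

Each $D\in V$ now has a \emph{level} $j$, defined by $\psi^{j+1}D_*<D<\psi^jD_*$. The levels of adjacent vertices differ by at most one. Let $j$ be the least level that occurs, and let $D'$ be slightly smaller than $\psi^{j+1}D_*$. Then $D'$ has level $j+1$ and is adjacent to all vertices of $V$ of levels $j$ and $j+1$. So we can replace all vertices of level $j$ by $D'$. Repeating this, we reach a single vertex.

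\smallskip\noindent\emph{Comparison of $\K$ and $\Sp$.}
For a simplex $\alpha=(D_0<\dots<D_j)$ of $\K$, put
\[
O_\alpha=\{E:\psi D_j<E<D_0\}\subset\Sp .
\]
If $\alpha\subset\alpha'$, then $O_{\alpha'}\subset O_\alpha$. The shell $\inter D_0\setminus\psi D_j$ is diffeomorphic to $\R^d\setminus0$. So $O_\alpha$ is homeomorphic to the space of balls containing $0$ in their interior. This is the quotient by $\Diff(\DD)$ of a space of embeddings homotopy equivalent to $O(d)$. By Fact~\ref{f:smale}, $O_\alpha$ is weakly contractible.

Let $\gamma\colon S^m\to\Sp$ be continuous. Enlarging the balls slightly, choose continuous families
\[
\gamma(b)<\gamma_0(b)<\dots<\gamma_m(b)<\psi^{-1}\gamma(b).
\]
Take the barycentric subdivision of a fine triangulation of $S^m$, and send the barycenter $v$ of each $i$-simplex to $\gamma_i(v)$. If the triangulation is fine enough, this defines a simplicial map $\lambda\colon S^m\to\K$ such that $\gamma(\alpha)\subset O_{\lambda(\alpha)}$ for every simplex $\alpha$.

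Since $\K$ is contractible, $\lambda$ extends to a simplicial map on a triangulated $(m+1)$-disk. We extend $\gamma$ over the barycentric subdivision of this disk by induction on the skeleta, sending the simplex $(\alpha_0\subset\dots\subset\alpha_j)$ into $O_{\lambda(\alpha_0)}$. This condition already holds on $S^m$, and there is no obstruction because the sets $O_\alpha$ are weakly contractible.
\end{proof}

We turn to Lemma~\ref{l:sink}. Let $\psi_b\in\Q(A)$, $b\in S^m$, be a continuous family. Choose $R$ such that all $\psi_b$ equal $A$ outside $(R-1)\DD$. Then $R\DD\in\Sp(\psi_b)$.

The inner products for which the derivative of $\psi_b$ at its fixed point is a contraction form a convex set. Hence there is a continuous family of affine embeddings $e_b\colon\DD\to\R^d$, onto small ellipsoids, such that
\begin{equation}\label{e:contr}
|e_b^{-1}\psi_be_b(x)|\le\rho|x|\qquad(x\in\DD)
\end{equation}
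for some $\rho<1$.

The set $\{(b,D):D\in\Sp(\psi_b)\}$ is open in the product of $S^m$ and the space of balls, so its projection to $S^m$ is a Serre microfibration. A Serre microfibration with weakly contractible fibers is a Serre fibration \cite[Lemma~2.2]{W}. By Lemma~\ref{l:balls}, the sections $b\mapsto e_b(\DD)$ and $b\mapsto R\DD$ are therefore homotopic.

Lift this homotopy to a homotopy of embeddings that starts at $e_b$. By Fact~\ref{f:smale}, we can continue it until the embeddings lie in $R\cdot O(d)$. Then, keeping the embeddings fixed, deform $\psi_b$ to $A$ through diffeomorphisms that equal $A$ outside $R\DD$. This is possible by Fact~\ref{f:smale}, though the intermediate maps need not be sinks. Altogether we have a homotopy of pairs $(\psi_{b,t},e_{b,t})$, $t\in[0,1]$, with these properties:
\begin{enumerate}
\item $\psi_{b,0}=\psi_b$ and $\psi_{b,1}=A$;
\item $\psi_{b,t}$ maps $e_{b,t}(\DD)$ into its interior, and every orbit enters this ball;
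\item an estimate of the form \eqref{e:contr} holds for $t=0$ and for $t=1$.
\end{enumerate}

Choose $\rho'<1$ and $\eps\in(0,1)$ such that all the maps $e_{b,t}^{-1}\psi_{b,t}e_{b,t}$ take $\DD$ into $\rho'\DD$ and have Lipschitz constant less than $1/\eps$. Let $\kappa_a$, $a\in[0,1]$, be a radial isotopy of $\DD$ that is the identity near $\partial\DD$ and satisfies
\[
\kappa_0=\mathrm{id},\qquad|\kappa_a(x)|\le|x|,\qquad\kappa_1(x)=\eps x\ \text{ on }\rho'\DD .
\]
Consider the diffeomorphisms
\[
\psi_{b,t,a}=\psi_{b,t}\circ\bigl(e_{b,t}\,\kappa_a\,e_{b,t}^{-1}\bigr),
\]
where the map in parentheses is extended by the identity.

For $a=1$ these are sinks: every orbit enters $e_{b,t}(\rho'\DD)$, and on this ball the map is conjugate to a contraction of $\rho'\DD$ into itself. For $t\in\{0,1\}$ they are sinks for all $a$, by (2) and (3). Moving $(t,a)$ along three sides of the square, from $(0,0)$ through $(0,1)$ and $(1,1)$ to $(1,0)$, we contract the family $\psi_b$ to $A$ inside $\Q(A)$.\qed

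\section{Proof of Proposition~\ref{p:glue}}\label{a:glue}

We need to assemble one smooth map from a stable and an unstable leafwise map. Two cases occur, and we treat them together. In each of them $hf=Lh$.
\begin{enumerate}
\item[(I)] $f\in\tX$, $h=h_f$, and $\eta^u$ and $\eta^s$ are a regular $u$-map and a regular $s$-map for $f$.
\item[(II)] $f=h=L$, $\eta^u\in\G^u$ and $\eta^s\in\G^s$.
\end{enumerate}
We always work with a compact family of such data, and implied constants depend only on this family. All new maps of $N$ are equivariant in the same way as $h$.

For a tangent vector $\xi=\xi^u+\xi^s$, decomposed according to the splitting of $f$, put
\[
\Pi_k^f\xi=(Df^k\xi^u,\ Df^{-k}\xi^s).
\]
We abbreviate $\Pi_k^L$ to $\Pi_k$. A smooth map $\Theta$ is an \emph{$(\eps,k)$-approximation} of $(\eta^u,\eta^s)$ if, for all $x$,
\begin{gather}
\dist(L^k\Theta x,\eta^uf^kx)\le\eps,\qquad\dist(L^{-k}\Theta x,\eta^sf^{-k}x)\le\eps,\label{e:c0}\\
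\bigl\|\Pi_k\,D\Theta(x)\,(\Pi_k^f)^{-1}-D^u\eta^u(f^kx)\oplus D^s\eta^s(f^{-k}x)\bigr\|\le\eps.\label{e:c1}
\end{gather}

\begin{lemma}\label{l:exist}
Given $\eps>0$, for all large $k$ there is a continuous family of $(\eps,k)$-approximations. It can be taken equal to $h$ on a closed set of parameters near which $\eta^u=\eta^s=h$ is a continuous family of smooth maps.
\end{lemma}

\begin{proof}
We first find smooth maps $\hat\eta^u$ that are $\delta$-close to $\eta^u$, together with their first derivatives along $E^u_f$. This needs an argument, since the foliation is only continuous.

Embed $M$ in a Euclidean space, and use a tubular retraction and a partition of unity. It then suffices to approximate a function $g$ that is smooth along the leaves, with continuous leafwise derivatives, and is supported in the interior of a small product neighborhood $V\subset N$. For each unstable plaque $Q$ of $V$, let $g_Q$ be a smooth extension of $g|Q$. On a neighborhood of $Q$, the functions $g_Q$ and $g$ are $\delta$-close, together with their first leafwise derivatives. Finitely many of these neighborhoods cover $V$.

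Let $\{\rho_i\}$ be the lift to $N$ of a finite smooth partition of unity on $M$ with small supports. For large $j$, the part of $V$ in the support of $\rho_if^{-j}$ is so thin in the stable direction that it lies in one of the chosen neighborhoods, say that of $Q(i)$. Take a smooth cutoff function $\chi$, supported in $V$ and equal to $1$ on the support of $g$, and put
\[
\hat g=\chi\sum_i(\rho_if^{-j})\,g_{Q(i)} .
\]
Then $\hat g-g=\chi\sum_i(\rho_if^{-j})(g_{Q(i)}-g)$. The leafwise derivatives of $\rho_if^{-j}$ are bounded independently of $j$, and so is the number of terms that are non-zero at any point. So $\hat g-g$ and its leafwise derivative are $O(\delta)$.

The approximation condition on $\hat g$ is open and convex. Hence a partition of unity in the parameter gives a continuous family $\hat\eta^u$, equal to $h$ where required. Choose $\hat\eta^s$ in the same way, and define
\[
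\Theta(x)=\bigl[L^{-k}\hat\eta^uf^kx,\ L^k\hat\eta^sf^{-k}x\bigr].
\]
If $\hat\eta^u=\hat\eta^s=h$, then $\Theta=h$. Below, $o(1)$ refers to $k\to\infty$ with $\hat\eta^u$ and $\hat\eta^s$ fixed.

We have $\hat\eta^s(f^{-k}x)\in h(f^{-k}x)\,c\,N^u$, where $c\in N^s$ is bounded. Therefore
\[
L^k\Theta(x)=\bigl[\hat\eta^u(f^kx),\ h(f^kx)L^{2k}(c)\bigr].
\]
Since $L^{2k}(c)\to1$, this point is within $O(\delta)+o(1)$ of $[\eta^uf^kx,hf^kx]=\eta^uf^kx$. This is the first half of \eqref{e:c0}. It also shows that
\[
L^k\Theta(x)=\hat\eta^u(f^kx)\exp\alpha(x),\qquad\alpha(x)\in\n^s,\quad|\alpha(x)|=O(\delta)+o(1).
\]

Differentiate this identity. Since $\n^s$ is a subalgebra, we get
\[
L^kD\Theta\,\xi\equiv\Ad(\exp(-\alpha))\,D\hat\eta^u\,(Df^k\xi^u+Df^k\xi^s)\pmod{\n^s}.
\]
Here $|Df^k\xi^s|=o(1)|\Pi_k^f\xi|$. Hence the $\n^u$-component of the left side is
\[
D^u\eta^u\,Df^k\xi^u+(O(\delta)+o(1))\,|\Pi_k^f\xi| .
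\]
This is the first row of \eqref{e:c1}. The remaining estimates follow by reversing time. Finally, take $\delta$ small and then $k$ large.
\end{proof}

\begin{lemma}\label{l:prop}
The following hold for small $\eps$, uniformly in $k\ge0$.
\begin{enumerate}
\item An $(\eps,k)$-approximation is a diffeomorphism.
\item In case \textup{(I)}, if $\Theta$ is an $(\eps,k)$-approximation, then $\Theta f\Theta^{-1}$ is an $(\eps',k)$-approximation of
\[
(\phi,\psi)=\bigl(\eta^uf(\eta^u)^{-1},\ \eta^sf(\eta^s)^{-1}\bigr),
\]
where $\eps'\to0$ as $\eps\to0$.
\item In case \textup{(II)}, an $(\eps,k)$-approximation of a pair $(\phi,\psi)\in\E^u\times\E^s$ is Anosov.
\item In case \textup{(II)}, let $F_0$ and $F_1$ be $(\eps,k)$-approximations of the same pair, and write $F_1(x)=F_0(x)\exp w(x)$. Then $F_t=F_0\exp(tw)$, $t\in[0,1]$, is an $(O(\eps),k)$-approximation of this pair.
\end{enumerate}
\end{lemma}

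\begin{proof}
(1) By \eqref{e:c1}, the map is a local diffeomorphism. The induced covering of $M$ is bijective on the fundamental group, so it has one sheet.

(2) Put $F=\Theta f\Theta^{-1}$ and $y=\Theta x$. By \eqref{e:c0}, $L^kFy=L^k\Theta fx$ is close to $\eta^uf^{k+1}x=\phi\eta^uf^kx$, which is close to $\phi L^ky$. The same holds for $L^{-k}$ and $\psi$. Next,
\[
\Pi_k^f\,Df(x)\,(\Pi_k^f)^{-1}=D^uf(f^kx)\oplus D^sf(f^{-k}x).
\]
So the chain rule, together with \eqref{e:c1} at $x$ and at $fx$, shows that $\Pi_kDF(y)\Pi_k^{-1}$ is close to $D^u\phi(L^ky)\oplus D^s\psi(L^{-k}y)$.

(3) Let $F$ be the approximation. Fix $j$ with $\m(D^u\phi^j)\ge4$ and $\|D^s\psi^j\|\le1/4$. By \eqref{e:c0}, for $i\le j$ the points $L^kF^ix$ and $L^{-k}F^ix$ are close to $\phi^iL^kx$ and $\psi^iL^{-k}x$. By \eqref{e:c1}, $\Pi_kDF^j(x)\Pi_k^{-1}$ is then close to $D^u\phi^j(L^kx)\oplus D^s\psi^j(L^{-k}x)$. The cone criterion applies to $F^j$ in the metric $|\Pi_k\cdot|$.

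(4) By \eqref{e:c0} we have $L^{\pm k}w=O(\eps)$, which gives \eqref{e:c0} for $F_t$. Put $J_t=L^kDF_t\,\Pi_k^{-1}$. Differentiating $L^kF_t=L^kF_0\exp(tL^kw)$ gives
\[
J_t=\Ad(\exp(-tL^kw))\,J_0+t\,\Lambda(tL^kw)\,L^kDw\,\Pi_k^{-1},
\]
where $\Lambda$ is the left-trivialized derivative of $\exp$, so that $\Lambda(0)=I$.

We have $L^k=(I\oplus L^{2k}|\n^s)\,\Pi_k$. So \eqref{e:c1} shows that $J_0$ and $J_1$ are bounded and differ by $O(\eps)$. Taking $t=1$ above, we find that $L^kDw\,\Pi_k^{-1}=O(\eps)$. Hence $J_t=J_0+O(\eps)$ for all $t$. The $\n^u$-component of this equation is the first row of \eqref{e:c1} for $F_t$. The second row is obtained in the same way, using $L^{-k}$.
\end{proof}

Now let $(\phi_{b,t},\psi_{b,t})\in\E^u\times\E^s$ be the null-homotopies in the statement of Proposition~\ref{p:glue}. Reparametrize them so that they equal $(L,L)$ for $t$ near $1$ and for $b$ near $\partial B$. Choose $\eps$ small for this compact family and for the family $(\eta_b^u,\eta_b^s)$, and then choose $k$ large. Lemma~\ref{l:exist} gives $(\eps,k)$-approximations $\Theta_b$ of $(\eta^u_b,\eta^s_b)$ and $F_{b,t}$ of $(\phi_{b,t},\psi_{b,t})$. They satisfy $\Theta_b=h_b$ on $\partial B$, and $F_{b,t}=L$ if $t=1$ or $b\in\partial B$.

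We apply Lemma~\ref{l:prop}. By (1), $\Theta_b\in\tD$. By (2), (4) and (3), the family $\Theta_bf_b\Theta_b^{-1}$ is homotopic in $\tX$ to $F_{b,0}$, rel $\partial B$. By (3), $F_{b,t}$ is a null-homotopy of $F_{b,0}$ in $\tX$.\qed

\section{Proof of Theorem~\ref{t:high}}\label{a:high}

Passing to inverses if necessary, assume that $d=d^u\ge6$. Choose a periodic point $p$ of $L$, of least period $q$, whose return map $A$ preserves the orientation of the unstable leaf. Such points exist: in the horseshoe of a homoclinic orbit of a fixed point, take an orbit that makes two homoclinic excursions, separated by distinct waiting times of equal parity.

Identify the leaf of $p$ with $N^u\cong\R^d$, so that $A$ is linear. Then
\[
W=(\R^d\setminus0)/A\cong S^1\times S^{d-1},
\]
and the unit sphere projects to a fiber $\Sigma_0$.

\subsection{Step 1: the invariant}

Let $f\in\tX$. In the unstable manifold of the periodic point $h_f^{-1}(p)\in M$, take a small ellipsoid $D$ defined by a quadratic form that is expanded by $Df^q$. Then $h_f(\partial D)$ projects to a locally flat sphere in $W$. Let $I(f)$ be its class up to ambient topological isotopy. (The use of orbit spaces here is modeled on the theory of Morse--Smale diffeomorphisms; see \cite{Pi}.)

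The admissible quadratic forms make up a convex set, and all the data vary continuously with $f$. By isotopy extension \cite{EK}, $I(f)$ is well defined and locally constant. It is clearly unchanged when $f$ is conjugated by an element of $\tD$.

As the lift of an element of $\X$ varies, the conjugacy on $M$ changes only by an element of the finite group $Z$. So each element of $\X$ has a finite set of invariants. This set is constant on components and invariant under $\D$. It therefore suffices to show that $I$ takes infinitely many values on Anosov diffeomorphisms isotopic to $L$.

\subsection{Step 2: knotted spheres}

We use the following result of Hatcher and Wagoner \cite[Part~II, Corollary~5.5]{HW}; see also \cite{H78} and the introduction of \cite{BG2}.

\begin{fact}\label{f:hw}
For $d\ge6$, the abelian group $\pi_0\Diff_\partial(S^1\times\DD^{d-1})$ contains an infinite direct sum of copies of $\mathbb Z/2$ that injects into $\pi_0\Top_\partial(S^1\times\DD^{d-1})$.
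\end{fact}

Extend these diffeomorphisms by the identity to $W$. The kernel of
\[
\pi_0\Top_\partial(S^1\times\DD^{d-1})\to\pi_0\Top(W)
\]
is a quotient of the fundamental group of the space of embeddings of the complementary solid torus in $W$. For smooth embeddings, this fundamental group is finitely generated by general position. It maps onto its topological counterpart by smoothing theory \cite{BL}, since $\Top(d)/O(d)$ is simply connected. So the kernel is a finitely generated abelian group. We obtain diffeomorphisms $\chi$ of $W$, trivial on $\pi_1$, that represent infinitely many classes in $\pi_0\Top(W)$.

The homeomorphisms that preserve $\Sigma_0$ represent only finitely many classes. Indeed, $\pi_0\Top(S^{d-1})$ is finite, and so is $\pi_0\Top_\partial(S^{d-1}\times[0,1])$, which by the Alexander trick is $\pi_1\Top(d)=\mathbb Z/2$. Hence the spheres $\chi(\Sigma_0)$ lie in infinitely many ambient topological isotopy classes.

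\subsection{Step 3: a source with a given sphere}

Fix one such $\chi$ and lift it to a diffeomorphism $\tilde\chi$ of $\R^d\setminus0$ commuting with $A$. By the $h$-cobordism theorem, the image of the unit sphere under $\tilde\chi$ is smoothly isotopic to the unit sphere. Precompose $\chi$ with a suitable map $\mathrm{id}\times\varsigma$, $\varsigma\in\Diff(S^{d-1})$; this does not change $\chi(\Sigma_0)$. We may then assume that the restriction of $\tilde\chi$ to the unit sphere is isotopic to the inclusion.

Isotopy extension now gives a diffeomorphism $\Xi$ of $\R^d\setminus0$ that equals $\tilde\chi$ near $0$ and the identity near infinity. The map $\Psi_0=\Xi^{-1}A\Xi$ equals $A$ near $0$ and near infinity, and it extends to a source on $\R^d$.

We can also arrange that $A^{-1}\Psi_0$ is isotopic to the identity in $\Diff_c(\R^d)$. Represent the inverse of its class by a diffeomorphism $\beta$ supported in a small distant ball, and replace $\Xi$ by
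\[
\Bigl(\prod_{j\ge0}A^{-j}\beta A^j\Bigr)\,\Xi .
\]
The factors in the product have disjoint supports. This replaces $\Psi_0$ by $\Psi_0\beta$. It changes $\chi$ by a diffeomorphism supported in a ball, so the topological isotopy class of $\chi$ is unchanged.

\subsection{Step 4: the Anosov diffeomorphism}

Let $P$ be the orbit of $p$. Using the isotopy from Step~3 to interpolate in the variable $z$, choose a smooth model $\Psi$, isotopic to $\hL$ with compact support, whose return map on the central leaf of $p$ is $\Psi_0$. It is good. By Lemma~\ref{l:model}, which holds in all dimensions, the implant $f=\overline{\Psi^\tau}$ lies in $\E^u$ for all small $\tau$. It is a smooth diffeomorphism isotopic to $L$.

Write $f(x)=L(x)\exp v(x)$, and note that $v$ is bounded independently of $\tau$. Summing a geometric series, we find that
\[
L^{-j}f^j(x)=x\,c_j(x),
\]
where the points $c_j(x)\in N^u$ converge as $j\to\infty$. They stay within a leafwise distance $R$ of the identity, with $R$ independent of $j$, $x$ and $\tau$. The map induced by $Df^j$ on $\n/\n^u$ is $L^j\Ad(c_j^{-1})$, which contracts exponentially. Thus $Df$ expands an invariant subbundle and contracts the quotient, and so $f$ is Anosov. Moreover, $h_f=\lim L^{-j}f^j$ moves points along the leaves by at most $R$.

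Fix a compact fundamental shell $\Omega\subset\R^d\setminus0$ for $A$. Choose $j$ large and then $\tau$ small. Then $\Xi$ is the identity near $A^j\Omega$, and $f^q=\Psi_0$ on a ball in the leaf of $p$ that is as large as we wish. On this ball $h_f\Xi^{-1}$ commutes with $A$, so it induces a homeomorphism of $W$. This homeomorphism is represented on $A^j\Omega$ by a map that moves points by at most $R$. So it is represented on $\Omega$ by a map that moves points by at most $\mu^{-j}R$. Since $\Top(W)$ is locally contractible \cite{EK}, it is isotopic to the identity when $j$ is large.

Finally, $f^q=A$ near $0$, so we may take a small round ball for $D$. We conclude that $I(f)$ is the class of the projection of $\Xi(\partial D)$, which is the class of $\chi(\Sigma_0)$. By Step~2, infinitely many classes occur.\qed

\end{document}
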